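# Linearization of three commuting germs with a neutral fixed point: the optimal condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact arithmetic condition on three rationally independent rotation numbers under which all commuting holomorphic germs with these rotation numbers are linearizable. The condition is sufficient for any number $d\ge3$ of germs. It is strictly weaker than the simultaneous versions of the conditions of Brjuno and of Pérez-Marco. The proofs follow heights through a tower of renormalizations, using estimates on Fatou coordinates with exponentially decaying errors.

## Introduction

Consider commuting germs of holomorphic maps
$$f_j(z)=e^{2\pi i\alpha_j}z+O(z^2),\qquad 1\le j\le d,$$
where $1,\alpha_1,\dots,\alpha_d$ are always assumed linearly independent over $\mathbb Q$. Call $\alpha=(\alpha_1,\dots,\alpha_d)$ *linearizing* if every such family is simultaneously conjugate to rotations near $0$. Which vectors are linearizing?

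For $d=1$ they are the Brjuno numbers, by the theorems of Brjuno [Brj] and Yoccoz [Yoc]. Moser [Mos] discovered that for several maps a *simultaneous* Diophantine condition is enough; see [FK] for the global theorem on the circle. Some condition is needed, since Pérez-Marco [PM2] built non-linearizable germs with uncountable centralizers. A simultaneous Brjuno condition is known to be sufficient [Rai]. Biswas [Bis] obtained a condition of Brjuno type by renormalization. For families without periodic orbits he obtained a weaker one, with the double logarithm of [PM1]. The problem of finding the exact restriction on the rotation numbers of commuting non-linearizable germs is discussed in [MY] and [ACE]. Here we solve it for three germs.

Let $\|\cdot\|$ be the distance to $\mathbb Z^d$ in the sup norm, and put $\operatorname{Log}x:=\max(1,\log x)$. The *best denominators* $1=q_0<q_1<\cdots$ of $\alpha$ are the integers at which $\|q\alpha\|$ reaches a new minimum. Define
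$$\mathcal L(\alpha,Q):=\sum_{q_k\le Q}\frac{\operatorname{Log}\operatorname{Log}q_{k+1}}{q_k}.$$
Let $p_k\in\mathbb Z^d$ be nearest to $q_k\alpha$, and let $\varepsilon_k:=\|q_k\alpha\|$. One entry of $(q_k\alpha-p_k)/\varepsilon_k$ equals $\pm1$. The other entries form a vector $\theta_k\in[-1,1]^{d-1}$, which has best denominators of its own. For $k<l$ set
$$S(k,l):=\varepsilon_k\,\mathcal L(\theta_k,\varepsilon_kq_l).$$
Our condition is that
$$\sum_{n}\frac{1}{q_{k_n}}\operatorname{Log}\min\big\{\operatorname{Log}q_{k_n+1},\;S(k_n,k_{n+1})\big\}<\infty\quad\text{for every sequence }k_1<k_2<\cdots.\tag{$*$}$$

**Theorem A.** *For $d=3$, the vector $\alpha$ is linearizing if and only if it satisfies $(*)$.*

One implication holds for any larger number of germs.

**Theorem B.** *For every $d\ge3$, a vector satisfying $(*)$ is linearizing.*

Evidently $(*)$ follows from $\mathcal L(\alpha,\infty)<\infty$, the simultaneous version of Pérez-Marco's condition, and hence from the simultaneous Brjuno condition. By the next statement, neither of these is optimal.

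**Theorem C.** *For every $d\ge3$ there is a linearizing $\alpha\in\mathbb R^d$ with $\mathcal L(\alpha,\infty)=\infty$.*

We do not determine the optimal condition for $d\ge4$.

The condition comes from the following mechanism. Suppose that the small divisor at $q_k$ costs a height $\lambda$ in logarithmic coordinates. We show that the maps $f_j^{\circ q_k}$ then extend, in a Fatou coordinate of one of them, to a depth exponential in $q_k\lambda$. Later small divisors of $\alpha$ are harmless until those of $\theta_k$ have used up this depth, and $S$ measures how fast they do so.

The analytic tool is due to Cheraghi [Che, §5], who used it to study post-critical sets of quadratic polynomials. One compares a change of coordinate with an explicit nearly conformal model by means of Green's formula. Since the error decays exponentially with the height, the resulting bounds are uniform and can be added along a tower of renormalizations. The non-linearizable examples are built by inverse renormalization, an idea of Yoccoz [Yoc] developed by Pérez-Marco [PM1, PM2]. We use a model with additional centers, which realizes the exponential depth above.

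### Frequently used notations

- $H_y:=\{z:\operatorname{Im}z>y\}$, and $B(E,r)$ is the $r$-neighborhood of $E$.
- $C$ and $c$ are positive constants depending only on $d$. They may change from line to line.
- A quantity is *large* if it exceeds a suitable such constant.
- We assume $|\alpha_j|\le1$, and put $\Gamma:=\mathbb Z+\mathbb Z\alpha_1+\dots+\mathbb Z\alpha_d$.
- For $\gamma=n_0+\sum n_j\alpha_j\in\Gamma$, its *size* is $\operatorname{sz}\gamma:=\max_j|n_j|$.

## 1. Preliminaries

### 1.1. Best approximations

The vector $(q_k,p_k)$ is primitive, and
$$1/(2\varepsilon_k)\le q_{k+1}\le(2/\varepsilon_k)^d.\tag{1}$$
The first inequality holds because $q_kp_{k+1}-q_{k+1}p_k\neq0$. The second is Dirichlet's theorem.

An interval $[N,2N)$ contains at most $2^d$ best denominators. Indeed, if $q_k$ is the first one, their error vectors lie in $[-\varepsilon_k,\varepsilon_k]^d$ and are more than $\varepsilon_k$ apart. In particular,
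$$\sum_{q_k\ge Q}q_k^{-s}\le CQ^{-s}\qquad(s=1/2,\,1).\tag{2}$$

### 1.2. Actions

Consider holomorphic maps $F$ defined, for every $R$, on some half-strip $\{|\operatorname{Re}z|<R,\ \operatorname{Im}z>y_R\}$, such that $F-\mathrm{id}$ tends to a constant at the top of these half-strips. Their germs at $i\infty$ form a group $\mathcal G$.

An *action* of $\Gamma$ is a homomorphism $\gamma\mapsto F_\gamma\in\mathcal G$ whose *deviations* $F_\gamma-\mathrm{id}-\gamma$ tend to $0$. A bound for a deviation on $H_y$ includes the assertion that $F_\gamma$ extends holomorphically to $H_y$. The action is *linearizable* if some $W\in\mathcal G$ satisfies $W\circ F_\gamma=W+\gamma$ for all $\gamma$. Through $e^{2\pi iz}$, commuting germs correspond to actions in which $F_1$ is a translation, and the two notions of linearizability agree.

We often use the following remarks. If $F\in\mathcal G$ commutes with the translation by $t>0$, it extends by periodicity from any half-strip of width greater than $t$ to the half-plane of the same height. By the Schwarz lemma, a bound $M$ for its deviation on $H_y$ improves to $Me^{-2\pi(\operatorname{Im}z-y)/t}$. If $F$ commutes with two translations of irrational ratio, it is a translation. So a map $W$ that linearizes two rationally independent elements linearizes the whole action.

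### 1.3. Changes of coordinates

The next two estimates are proved in Section 6.

**Proposition 1.1.** *Let $\mu$ be a $1$-periodic Beltrami coefficient on $\mathbb C$ with $|\mu|\le\eta\le1/4$. The solution $\Phi$ of the Beltrami equation fixing $0$ and $1$ satisfies $\Phi(z+1)=\Phi(z)+1$, and:*

*i. The oscillation of $\Phi-\mathrm{id}$ on any disk of radius $2$ is at most $C\eta$.*

*ii. If $|\mu|\le\eta e^{-b(\operatorname{Im}z-y)}$ on $H_y$, with $b>0$, then $\Phi-\mathrm{id}$ has a limit at $i\infty$, and its oscillation on $H_y$ is at most $C\eta(1+1/b)$.*

A *steep path* is a curve $\{g(y)+iy:y>y_0\}$, where $y_0\ge-\infty$ and $g$ is $1$-Lipschitz.

**Proposition 1.2.** *Let $\ell$ be a steep path, vertical above the height $y_1$. Let $A$ be holomorphic on $B(\ell,100)$, with*
$$|A(z)-z-1|\le\eta\min\{1,e^{-b(\operatorname{Im}z-y_1)}\},$$
*where $\eta$ is small and $0<b\le10$. There is a holomorphic $\Phi$ on $B(\ell,50)$ with $\Phi\circ A=\Phi+1$ and $|\Phi'-1|\le C\eta$. Moreover, $\Phi-\mathrm{id}\to0$ at $i\infty$, and $|\Phi-\mathrm{id}|\le C\eta(1+1/b)$ above the height $y_1$.*

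## 2. Commuting maps near the identity

Throughout this section $A,B_1,\dots,B_r$ are holomorphic on $H_{-2}$ and commute with one another and with $z\mapsto z+1$. They move points by at most a small constant $\eta_1$. At $i\infty$ we have $A-\mathrm{id}\to a>0$ and $B_j-\mathrm{id}\to b_j\in[-a,a]$. We assume that no element of $\mathcal G$ conjugates all of $A,B_1,\dots,B_r$ to translations.

Define
$$v:=A-\mathrm{id},\qquad X:=v/a,\qquad h:=\inf\{y\ge0:|X|\le3\text{ on }H_y\}.$$
Then
$$|X-1|\le4e^{-2\pi(\operatorname{Im}z-h)}\quad\text{on }H_h.\tag{3}$$
Let $Z$ solve $Z'=X(Z)$ with $Z(w)-w\to0$ at $i\infty$. By (3), it is defined on $H_{h+2}$, it commutes with the translation by $1$, and $|Z-\mathrm{id}|,|Z'-1|\le10^{-3}$ there.

### 2.1. Continuation along a path

In the parabolic case, a commuting map acts on the Écalle cylinder as a translation; see for instance [ACE]. The next lemma is a quantitative relative of that fact.

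**Lemma 2.1.** *Suppose that $Z$ continues, with values in $H_0$, along a steep path that is vertical above the height $h+3$ and ends at a height $y_0\le h+2$. Then $y_0>-\infty$, and there is $W\in\mathcal G$, with $W-\mathrm{id}\to0$, such that:*

*i. $WAW^{-1}$ is a translation, and each $WB_jW^{-1}$ has deviation at most $a$ on $H_{(y_0+h)/2+4}$.*

*ii. For $R\ge2$, we have $|W-\mathrm{id}|\le1$ and $|W'-1|\le1/20$ on $\{|\operatorname{Re}z|<R,\ \operatorname{Im}z>h+C+\log R\}$.*

*Proof.* By periodicity, assume that the vertical part of the path has real part in $[0,1]$.

*Step 1. The Fatou coordinate.* Let $\ell$ be the path dilated by $1/a$, and put $\tilde Z(\xi):=Z(a\xi)$. The equation $\tilde Z'=v(\tilde Z)$ continues $\tilde Z$ to $B(\ell,200)$, with values in $H_{-1}$. On $H_{-1}$ we have $|v'|,|B_j'-1|\le\eta_1$, so $|\tilde Z''/\tilde Z'|\le\eta_1$.

Fix $B=B_j$ and $\xi_0\in\ell$. Use the affine coordinate centered at $\tilde Z(\xi_0)$ with unit $v(\tilde Z(\xi_0))\neq0$. On the disk of radius $200$, up to errors $O(\eta_1)$, the map $\tilde Z(\xi_0+\cdot)$ is the identity, $A$ is the translation by $1$, and $B$ is the translation by
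$$\varrho(\xi_0):=\frac{B-\mathrm{id}}{A-\mathrm{id}}\big(\tilde Z(\xi_0)\big).$$
Thus $A$ lifts under $\tilde Z$ to a map $\tilde A$ on $B(\ell,100)$. By (3), Proposition 1.2 applies to $\tilde A$ with $\eta=C\eta_1$, $b=2\pi a$ and $y_1=(h+3)/a$. Let $\Phi$ be the resulting coordinate, and define $W:=a\Phi(Z^{-1}/a)$ near the image of the vertical part.

On the half-strip in ii, both $|v-a|$ and $|v'|$ are at most $a/(10^4R)$. Each point of it reaches the domain of $W$ within $3R/a$ iterates of $A^{\pm1}$. The relation $W\circ A=W+a$ therefore extends $W$ to an element of $\mathcal G$ satisfying ii.

*Step 2. We have $|\varrho|<2$ on $\ell$.* This holds near the top, where $\varrho\to b_j/a$. Suppose that $|\varrho|\le2$ at $\xi_0$ and above it. Around each such point $\xi$, the map $B$ lifts to a map $\tilde B$ on $B(\xi,40)$ that commutes with $\tilde A$. The function $\Phi\tilde B\Phi^{-1}-\mathrm{id}$ is $1$-periodic on $B(\Phi(\xi),20)$, and is within $C\eta_1$ of $\varrho(\xi)$.

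These functions combine into one periodic function on $H_{\operatorname{Im}\Phi(\xi_0)-10}$, bounded by $3$ and tending to $b_j/a$. By the Schwarz lemma, it is within $4e^{-20\pi}$ of $b_j/a$ at and above the height of $\Phi(\xi_0)$. Hence $|\varrho(\xi_0)|<2$, and the claim follows by continuity.

*Step 3.* Along $\ell$, the height of $\Phi(\xi)$ decreases at least half as fast as that of $\xi$. So the last estimate gives i. If $y_0=-\infty$, the periodic functions are bounded and entire, hence constant. Then $W$ conjugates all the maps to translations, contrary to our assumption. ∎

A *ray of slope* $\sigma\in[-1,1]$ is the image of a line of direction $\sigma-i$ under $Z$, continued downward as long as it stays in $H_0$. By Lemma 2.1, every ray ends in finite time. Since $X$ is bounded, it lands on $\mathbb R$.

### 2.2. The height and the depth

**Lemma 2.2.** *We have $h\le C+\operatorname{Log}\operatorname{Log}(1/a)$.*

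*Proof.* We claim that $\min|X|\le1$ on every circle $C_y:=\{\operatorname{Im}z=y\}/\mathbb Z$ with $y>0$. Take $Y>\max(y,h+3)$, so that the flow of $iX$ is transverse to $C_Y$. Let $U\subset C_y$ be the open set of points whose forward orbit in $H_0/\mathbb Z$ reaches $C_Y$. The holonomy $U\to C_Y$ preserves the form $\operatorname{Re}(dz/X)$. It is onto, because all rays of slope $0$ land on $\mathbb R$. Thus
$$1=\int_{C_Y}\operatorname{Re}\frac{dz}{X}\le\int_{C_y}\frac{|dz|}{|X|},$$
which proves the claim.

Beurling's theorem [Ran, §4.5] states the following. If $u\le M$ is subharmonic on the unit disk, and $\inf u\le0$ on each circle about $0$, then $u(\zeta)\le\frac{4M}\pi\arctan|\zeta|^{1/2}$. Applied to $\log|X|$ in the variable $e^{2\pi iz}$, it gives $\log|X|\le2e^{-\pi\operatorname{Im}z}\log(1/a)$. The lemma follows. ∎

**Lemma 2.3.** *If $h$ is large, the path in Lemma 2.1 can be chosen so that part i holds on $H_{-e^{ch}}$.*

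*Proof.* Let $H_{y_*}$ be the largest half-plane to which $Z$ extends with values in $H_0$. Then $y_*\le h+2$. The map $Z$ is injective there, since $Z(w)=Z(w')$ implies $Z(w+is)=Z(w'+is)$ for all $s>0$. By Koebe's theorem, $|X|\le2$ on $H_{y_*+C}$, so $y_*\ge h-C$.

Parametrize the rays by $w=x+iy_*+s(\sigma-i)$. Let $D$ be the supremum of the values of $s$ at which they end. It suffices to prove $h\le C\operatorname{Log}D$.

*Step 1. If rays of slopes $\sigma_1<\sigma_2$ meet at $z$, they have the same parameter $s$ there, and $s(\sigma_2-\sigma_1)\le1$.*

Each ray separates $H_0$, and all crossings of the two rays have the same sign. So they meet only once. Join them very high up by the $Z$-image of a horizontal segment. This produces a Jordan curve whose positively oriented tangent is successively $(i-\sigma_1)X$, $-X$ and $(\sigma_2-i)X$.

The three exterior angles add up to $2\pi$. So $X$ has winding number zero along the curve, and has no zero inside. Then $\int dz/X$ maps the inside conformally onto a Euclidean triangle, and its inverse continues $Z$. This gives the equality of the parameters.

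If $s>0$, the triangle meets the line $\operatorname{Im}w=y_*$ in an interval of length $s(\sigma_2-\sigma_1)$. Were this length greater than $1$, periodicity would extend $Z$ to a larger half-plane.

*Step 2. Length and area.* Let $E$ be the set of $(x,\sigma,s)$, with $x\in[0,1]$, for which the corresponding point of the ray satisfies $0<\operatorname{Im}z<h$. On $E$ we have $-C\le s\le D$. Every ray crosses this band, so $\int_E|X|\ge h$.

For fixed $\sigma$, the map $(x,s)\mapsto z\bmod1$ is injective with Jacobian $|X|^2$. By Step 1, the slopes of the rays through a given $z$ form a set of measure at most $C/(1+|s|)$. The band has area $h$ in the cylinder. Hence $\int_E|X|^2(1+|s|)\le Ch$, and
$$h^2\le\int_E|X|^2(1+|s|)\cdot\int_E\frac1{1+|s|}\le Ch\operatorname{Log}D.\qquad∎$$

## 3. The renormalization tower

This section proves Theorem B. In §§3.1–3.2 we allow any $d\ge2$, since the results are also applied to the vectors $\theta_k$. We fix a sufficiently small constant $\eta$. Throughout, $F$ is a non-linearizable action in which $F_1$ is a translation.

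### 3.1. One small divisor

**Proposition 3.1.** *Write $q=q_k$, $\varepsilon=\varepsilon_k$ and $\delta=q\alpha-p_k$, so that $\varepsilon\in\Gamma$. Suppose that $\varepsilon$, and the deviations of the $F_{\alpha_j}$ on $H_0$, are at most $\eta q^{-6}$. Then there is $\lambda>0$ with the following properties.*

*i. $q\lambda\le C\operatorname{Log}\operatorname{Log}q_{k+1}$, and $|F_\varepsilon-\mathrm{id}|\le4\varepsilon$ on $H_\lambda$.*

*ii. If $|F_\varepsilon-\mathrm{id}|\le2\varepsilon$ on $H_0$, then $q\lambda\le C$.*

*iii. If $q\lambda$ is large, there is $W\in\mathcal G$ such that $WF_\varepsilon W^{-1}$ is a translation, and the maps $WF_{\delta_j}W^{-1}$ have deviation at most $\varepsilon$ on $H_{-D}$, where $D=e^{cq\lambda}/q$. Moreover, $|W-\mathrm{id}|\le C/q$ and $|W'-1|\le1/10$ on*
$$\{|\operatorname{Re}z|<5,\ \operatorname{Im}z>\lambda+C(\operatorname{Log}q)/q\}.$$

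*Proof.* As $(q,p_k)$ is primitive, there are integers $n_0$ and $0\le n_j<q$ with $n_0q+\sum n_jp_{k,j}=1$. The element $\tau:=n_0+\sum n_j\alpha_j$ satisfies $|q\tau-1|\le dq\varepsilon$. The maps $F_\tau$ and $F_{\pm\delta_j}$ have $1$-periodic deviations of size at most $C\eta q^{-5}$ on $H_{3\tau}$.

Dilate by $1/\tau$, and apply Proposition 1.2 to $F_\tau$ along the imaginary axis, with $b=2\pi\tau$. The functional equation extends the coordinate $\Phi$ to $\{|\operatorname{Re}z|<10q,\ \operatorname{Im}z>C\}$, with
$$|\Phi-\mathrm{id}|,\ |\Phi'-1|\le C\eta q^{-3}.$$
In this coordinate, $F_\varepsilon$ and the $F_{\delta_j}$ commute with the translation by $1$. After a vertical shift by a constant $C_1$, they satisfy the assumptions of Section 2, with $a=\varepsilon/\tau$.

Put $\lambda:=\tau(h+C_1+1)$. Part i follows from Lemma 2.2, inequality (1), and the $1$-periodicity of $F_\varepsilon-\mathrm{id}$. In ii we have $h=0$. For iii, compose $\Phi$ with the map given by Lemma 2.3, and use Lemma 2.1-ii with $R=8q$. ∎

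### 3.2. Successive normalizations

We use Brjuno's scheme of doubling the order of tangency. Put $r_N:=C_0(\operatorname{Log}N)/N$, where $C_0$ is large compared with $1/\eta$ and the constants above.

**Proposition 3.2.** *Suppose that the $F_{\alpha_j}$ have deviation at most $1$ on $H_0$. For $N=1,2,4,\dots$ there are heights $y_N$, with $y_1=0$, and actions $F^1=F$, $F^{2N}=\psi_N^{-1}F^N\psi_N$, such that:*

*i. The $F^N_{\alpha_j}$ have deviation at most $e^{-2\pi N(\operatorname{Im}z-y_N)}$ on $H_{y_N}$.*

*ii. $\psi_N-\mathrm{id}$ is $1$-periodic, and $|\psi_N-\mathrm{id}|,|\psi_N'-1|\le\eta N^{-2}$ on $H_{y_{2N}-r_N}$.*

*iii. $y_{2N}=y_N+3r_N+\sum_{N\le q_k<2N}\lambda_k$. At most one of these $\lambda_k$ is non-zero, and that one comes from Proposition 3.1 applied to $F^N$ on $H_{y_N+r_N}$.*

*Proof.* Given $F^N$, let $q_k$ be the last best denominator below $2N$, and put $\varepsilon=\varepsilon_k$. Call $N$ *resonant* if $\varepsilon\le\eta(2N)^{-6}$. If $N$ is resonant and $q_k\ge N$, take $\lambda_k$ from Proposition 3.1. All other terms of the sum in iii are zero. Put $y:=y_{2N}-2r_N$.

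At resonant stages we maintain the bound
$$|F^N_\varepsilon-\mathrm{id}|\le5\varepsilon\quad\text{on }H_y.\tag{4}$$
When $q_k\ge N$, it holds with $4\varepsilon$. Otherwise $N/2$ was resonant with the same $k$. By ii, the conjugation at a stage $M$ multiplies the bound by at most $1+3\eta M^{-2}$, and the product of these factors is less than $5/4$.

Write the deviation of $F^N_\gamma$ as $\sum_{m\ge N}c_m(\gamma)e^{2\pi imz}$. For $N\le m<2N$, commutation gives
$$c_m(\gamma)=b_m(e^{2\pi im\gamma}-1),$$
with $b_m$ independent of $\gamma$. If $N$ is not resonant, choose $\gamma=\alpha_j$ with $\|m\alpha_j\|\ge\varepsilon$. If $N$ is resonant, choose $\gamma=\varepsilon$, and use (4) with $|e^{2\pi im\varepsilon}-1|\ge4\varepsilon$. In both cases $|b_m|\le\eta^{-1}(2N)^6e^{2\pi my}$.

Hence $\psi_N(z):=z+\sum_{N\le m<2N}b_me^{2\pi imz}$ satisfies ii. The deviations of the conjugated generators are at most $1$ on $H_{y_{2N}}$, and their Fourier modes below $2N$ vanish. The Schwarz lemma gives i for $2N$. ∎

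The composition $\Psi_{N,N'}:=\psi_N\circ\dots\circ\psi_{N'/2}$ maps $H_{y_{N'}}$ into $H_{y_{2N}-r_N}$. It differs from the identity by at most $1/100$, and so does its derivative from $1$. Also,
$$y_N\le C+C\mathcal L(\alpha,N).\tag{5}$$
If the $y_N$ were bounded, the maps $\Psi_{1,N}$ would converge to a conjugacy between $F$ and the translations. Since $\sum r_N<\infty$, we conclude that
$$\sum_k\lambda_k=\infty.\tag{6}$$

### 3.3. The gap between two losses

Now let $d\ge3$. After a vertical translation, Proposition 3.2 applies to $F$. Let $J$ be the set of $k$ with $q_k$ large and $\lambda_k\ge q_k^{-1/2}$.

**Lemma 3.3.** *If $k<l$ belong to $J$, then $q_k\lambda_k\le C\operatorname{Log}S(k,l+1)$.*

*Proof.* Let $N<N'$ be the stages at which $\lambda_k$ and $\lambda_l$ appear. Use the notation of Proposition 3.1 for $k$, with heights measured from $y_N+r_N$. Put $G:=WF^NW^{-1}$.

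Restrict $G$ to the group generated by the $\delta_j$, and dilate by $1/\varepsilon$. The result is a non-linearizable action with rotation vector $\theta_k$ and deviations at most $1$ on $H_{-D/\varepsilon}$. Apply Proposition 3.2 to it up to the largest power of two $M\le\varepsilon q_{l+1}$. Such an $M$ exists by (1), since $\varepsilon_l\le\eta q_l^{-6}$. In the original scale, (5) provides a conjugacy $\Psi$ with $|\Psi-\mathrm{id}|\le\varepsilon$ and $|\Psi'-1|\le1/100$ above the height
$$-D+C\big(1+S(k,l+1)\big).$$
As $D=e^{cq\lambda}/q$ and $q\lambda\ge\sqrt q$, it suffices to show that this height exceeds $-1$. Suppose it does not.

Put $\hat G:=\Psi^{-1}G\Psi$. By Proposition 3.1-iii, for $\gamma\in\{1,\alpha_1,\dots,\alpha_d\}$ the deviation of $\hat G_\gamma$ is $\varepsilon$-periodic and at most $1$ on $H_{y'}$, where $y'=\lambda+C(\operatorname{Log}q)/q$.

The modes $e^{2\pi imz/\varepsilon}$ of this deviation vanish for $m<M$. Indeed, the corresponding modes of $\hat G_{\delta_j}$ vanish. So commutation would force $e^{2\pi im\delta_j/\varepsilon}=1$, for all $j$, at the first non-zero mode $m<M$, which is impossible. Since $M/\varepsilon\ge1/(4\varepsilon_l)$, on $H_{y'+1/q}$ these deviations are at most
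$$\exp\Big(-\frac{\pi}{2q\varepsilon_l}\Big)\le\varepsilon_l^2.$$
Composing at most $2q_l$ of the maps or their inverses, we find $|\hat G_{\varepsilon_l}-\mathrm{id}|\le1.1\,\varepsilon_l$ on $H_{y'+3/q}$.

Return through $\Psi$ and $W$, and use $1$-periodicity. This gives $|F^N_{\varepsilon_l}-\mathrm{id}|\le1.5\,\varepsilon_l$ above the height $\lambda+r_N$, that is, on the half-plane $H_{y_{2N}-r_N}$ of Proposition 3.2. Conjugating by $\Psi_{N,N'}$ yields $|F^{N'}_{\varepsilon_l}-\mathrm{id}|\le2\varepsilon_l$ on $H_{y_{N'}+r_{N'}}$. By Proposition 3.1-ii, $q_l\lambda_l\le C$, contrary to $l\in J$. ∎

*Proof of Theorem B.* Suppose that a non-linearizable $F$ exists. By (2) and (6), $\sum_{k\in J}\lambda_k=\infty$. List $J$ as $k_1<k_2<\cdots$. The function $S(k,l)$ is non-decreasing in $l$, so Lemma 3.3 and Proposition 3.1-i give
$$\lambda_{k_n}\le\frac C{q_{k_n}}\operatorname{Log}\min\big\{\operatorname{Log}q_{k_n+1},\ S(k_n,k_{n+2})\big\}.$$
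Thus $(*)$ fails along $(k_{2n})$ or along $(k_{2n+1})$. ∎

## 4. Non-linearizable triples

In this section $d=3$. We construct a non-linearizable action when $(*)$ fails, which completes the proof of Theorem A.

### 4.1. Inverse renormalization

A *resonance* $(V,\pi,\nu,L)$ consists of a large number $\nu$, called its frequency, a number $L\in[\sqrt\nu,\nu^2]$, a subgroup $V\subset\Gamma$ generated by elements of size at most $\nu$, and a surjective homomorphism $\pi:V\to\mathbb Z$, such that
$$|\gamma-\pi(\gamma)/\nu|\le\operatorname{sz}(\gamma)\exp(-e^L)\qquad(\gamma\in V).\tag{7}$$
Its kernel is denoted by $K$. Suppose that $P\subset V$ is generated by elements $g_j$ of size at most $\nu$. Then $P\cap K$ is generated by elements of size at most $\nu^4$. If $P\not\subset K$, take the elements $\pi(g_j)g_k-\pi(g_k)g_j$, divided by the gcd of the $\pi(g_j)$.

For a given action, a subgroup is *$\nu$-controlled on $H_y$* if all its elements of size at most $\nu^4$ have deviation at most $e^{-\sqrt\nu}$ on $H_y$.

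**Proposition 4.1.** *Let $(V,\pi,\nu,L)$ be a resonance, and let $P\subset V$ be generated by elements of size at most $\nu$. Let $t\in(0,1]$ be an element of $V\setminus K$ of size at most $\nu$, with $t\in P$ unless $P\subset K$. Let $-\nu\le x\le y\le\nu$ and $\nu'\ge\exp(\nu^3)$.*

*Let $G$ be an action in which some $G_{t'}$, $0<t'\le1$, is a translation. Assume that the groups $\Gamma$, $V$, $K$, $P\cap K$ are $\nu'$-controlled on $H_y$, $H_x$, $H_{x-e^{L/3}}$, $H_{-\nu'}$, respectively. Assume also one of the following:*

*(a) $G_\kappa$ is a translation for every $\kappa\in P\cap K$;*

*(b) $|\kappa|\le\operatorname{sz}(\kappa)\exp(-e^{21\nu^2})$ for every $\kappa\in P\cap K$.*

*Then there is $\Theta\in\mathcal G$ such that $F:=\Theta^{-1}G\Theta$ has these properties.*

*i. $F_t$ is a translation. The groups $\Gamma$, $V$, $P$ are $\nu$-controlled on $H_{y+1/\sqrt\nu}$, $H_{x-L/(20\nu)}$, $H_{-\nu}$, respectively.*

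*ii. $|\Theta-\mathrm{id}|\le e^{-2\sqrt\nu}$ on $\{|\operatorname{Re}z|<4,\ \operatorname{Im}z>y+1/\sqrt\nu\}$.*

*iii. The maps $F_\kappa$ with $\kappa\in K$ and $\operatorname{sz}\kappa\le\nu^4$ have a common fixed point in the rectangle $|\operatorname{Re}z|\le1$, $x+1/\nu\le\operatorname{Im}z\le x+1$.*

*Proof.* Let $u_\gamma$ denote the deviation of $G_\gamma$. Those used below are bounded by $\epsilon:=e^{-\sqrt{\nu'}}\le\exp(-e^{21\nu^2})$, and they decay exponentially with the height.

*Step 1. Algebra.* Put $m:=\pi(t)$, $\tau:=t/m$ and $\beta(\gamma):=\gamma-\pi(\gamma)\tau$. By (7), $1\le m\le2\nu$ and $|\nu\tau-1|\le e^{-\nu}$. The element $m\beta(\gamma)$ lies in $K$, and in $P\cap K$ when $\gamma\in P$. So for $\gamma\in V$ of size at most $\nu^C$,
$$|\beta(\gamma)|\le\nu^C\exp(-e^L);\qquad|\beta(\gamma)|\le\nu^C\exp(-e^{21\nu^2})\ \text{ if }\gamma\in P\text{ and (b) holds}.\tag{8}$$

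Choose $T\in V$ with $\pi(T)=1$. Choose $t_0\in P$ such that $m_0:=\pi(t_0)>0$ generates $\pi(P)$; if $P\subset K$, take $t_0=t$ and $m_0=m$ instead. By reducing Bézout coefficients modulo $m$, both can be chosen of size at most $\nu^C$.

For $j=j_0+j_1m_0+j_2m$, with $0\le j_0<m_0$ and $0\le j_1<m/m_0$, define
$$\gamma_j:=j_0T+j_1t_0+j_2t,\qquad a_j:=-\beta(\gamma_j),\qquad\kappa_j(\gamma):=\gamma+\gamma_j-\gamma_{j+\pi(\gamma)}.$$
The quantities $a_j$, $\gamma_{j+1}-\gamma_j$ and $\kappa_j(\gamma)$ are $m$-periodic in $j$. The element $\kappa_j(\gamma)$ lies in $K$, and in $P\cap K$ if $\gamma\in P$. Its size is at most $\nu^C$ when $\operatorname{sz}\gamma\le\nu^4$. Moreover,
$$\kappa_j(\gamma)+a_j-a_{j+\pi(\gamma)}=\beta(\gamma).\tag{9}$$

*Step 2. The model.* Let $N$ be an even integer nearest to $e^{L/2}$ in case (a), and nearest to $e^{21\nu^2}$ in case (b). Put $x_1:=x+4\tau$, and
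$$\zeta:=e^{2\pi i(z-ix_1)/\tau},\qquad\xi:=1+\zeta/N,\qquad X(z):=(\xi^{N+1}-\xi)/\zeta.$$
Then $X$ is entire and $\tau$-periodic, with $|X|\le(1+|\zeta|/N)^N$.

Call *cuts* the curves where $\xi^N\in[1,\infty)$ or $\xi\in(-\infty,0]$. They include the lines $\operatorname{Re}z\in\tau\mathbb Z$. On the strip $\Sigma_j:=\{j\tau<\operatorname{Re}z<(j+1)\tau\}$ minus the cuts, define, with principal logarithms,
$$\omega_j(z):=ix_1+\frac\tau{2\pi i}\big(i\pi-N\log\xi+\log(1-\xi^N)\big).$$
Thus $e^{2\pi i(\omega_j-ix_1)/\tau}=1-\xi^{-N}$ and $\omega_j'=1/X$. We record three facts.

- Above the height $x_1+\tau$, we have $0<\operatorname{Re}\omega_j<\tau$ and $|\omega_j(z)+j\tau-z|\le C\tau|\zeta|$.
- If $|\zeta|\le N/2$, then $\operatorname{Im}\omega_j\ge x+3\tau-\tau|\zeta|$.
- For $|k|<N/2$, the two sides of the cut $\arg\xi=-2\pi k/N$ go to the slits $I_k$ and $I_{k+1}$, where $I_k:=k\tau+i(x_1,\infty)$. The two boundary values differ by $\tau$.

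The *far cut* $\xi\le0$ lies in $|\zeta|\ge N$. Its sides go to the slits $I_{N/2}$ and $I_{1-N/2}$, and to the lines $\operatorname{Re}\omega=(1\pm N)\tau/2$.

*Step 3. A new conformal structure.* Define
$$(\sigma_{j,k},a_{j,k}):=\begin{cases}(kT,\ a_j),&k\le0,\\((k-1)T+\gamma_{j+1}-\gamma_j,\ a_{j+1}),&k\ge1.\end{cases}$$
Let $\varphi:\mathbb R\to\mathbb R$ be smooth, zero on $[0,\tau]$, and locally constant outside the intervals $\tau[k+\frac14,k+\frac13]$. We require $\varphi(k\tau)=k\beta(T)$ for $k\le0$, $\varphi(k\tau)=(k-1)\beta(T)$ for $k\ge1$, and $|\varphi'|\le C\nu|\beta(T)|$.

Let $\rho$ be a cutoff with gradient at most $C\nu$. It equals $1$ on $\{|\operatorname{Re}\omega|\le\tau/8,\ \operatorname{Im}\omega\ge x+3\tau\}$ and is supported in $\{|\operatorname{Re}\omega|<\tau/4,\ \operatorname{Im}\omega>x+2\tau\}$. Put
$$\chi_j(\omega):=\omega+a_j+\varphi(\operatorname{Re}\omega)+\sum_{|k|\le N}\rho(\omega-k\tau)\,u_{\sigma_{j,k}}(\omega-k\tau+a_{j,k}).$$
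This is a diffeomorphism of $\mathbb C$ whose differential is within $\nu^C\exp(-e^L)$ of the identity. It is a translation near the lines $\operatorname{Re}\omega\in\tau(\mathbb Z+\frac12)$. Within distance $\tau/8$ of $I_k$, for $|k|\le N$, it equals $G_{\sigma_{j,k}}(\omega-k\tau+a_{j,k})$. Consequently,
$$\begin{aligned}\chi_j(\omega+\tau)&=G_T(\chi_j(\omega))&&\text{near }I_k,\ 0<|k|<N/2,\\ \chi_j(\omega+\tau)&=G_{\gamma_{j+1}-\gamma_j}(\chi_{j+1}(\omega))&&\text{near }I_0.\end{aligned}\tag{10}$$

Let $\mu$ be the Beltrami coefficient of $\chi_j\circ\omega_j$ on each $\Sigma_j$. It is $t$-periodic and bounded by $\nu^C\exp(-e^L)$. It vanishes near every point of a cut other than a zero of $X$. Above the height $x_1+\tau$ only the terms $u_\sigma$ contribute, so $\mu$ decays exponentially there.

Apply Proposition 1.1 after dilating by $1/t$. We obtain a solution $\Phi$ of the Beltrami equation that commutes with the translation by $t$, with $\Phi-\mathrm{id}\to0$ at $i\infty$ and
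$$|\Phi-\mathrm{id}|\le e^{-\nu}\quad\text{on }H_{-2\nu}.\tag{11}$$

*Step 4. The maps.* Fix $\gamma\in V$ of size at most $\nu^4$, and write $j'=j+\pi(\gamma)$ and $\kappa_j=\kappa_j(\gamma)$. For $z\in\Sigma_j$ off the cuts, define $s(z)$ by
$$\chi_{j'}\big(\omega_j(z)+s(z)\big)=G_{\kappa_j}\big(\chi_j(\omega_j(z))\big).\tag{12}$$
By (9), $|s|\le2|\beta(\gamma)|+6\epsilon$ wherever $G_{\kappa_j}$ is controlled or is a translation.

Let $f_\gamma(z)$ be $\pi(\gamma)\tau$ plus the image of $z$ under the flow of $X$ for the complex time $s(z)$. We claim that it is defined, with
$$|f_\gamma(z)-z-\pi(\gamma)\tau|\le e^{-\nu},\tag{13}$$
on $H_{x-L/(20\nu)-\tau}$, and on $H_{-\nu-1}$ if $\gamma\in P$.

On $H_{x-L/(20\nu)-2\tau}$ we have $|\zeta|\le e^{L/3}\le N/2$. So $\operatorname{Im}\omega_j>x-e^{L/3}+1$ and $|X|\le\exp(e^{L/3})$, and (8) gives (13).

Now let $\gamma\in P$. On $H_{-2\nu}$ we have $|\zeta|\le e^{20\nu^2}$.

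- In case (a), $G_{\kappa_j}$ is a translation, and $|X|\le(1+e^{20\nu^2})^N\le\exp(e^L/2)$.
- In case (b), $|\zeta|\le N/2$, so $\operatorname{Im}\omega_j>-\nu'+1$. Also $|X|\le\exp(e^{20\nu^2})$.

In both cases (8) gives (13).

The definitions of $s$ on the two sides of a cut agree in a neighborhood of it. Except on the far cut, this follows from (10), the commutativity of $G$, and the identity
$$\kappa_j+(\gamma_{j+1}-\gamma_j)=(\gamma_{j'+1}-\gamma_{j'})+\kappa_{j+1}.$$
The far cut is met only in case (a), with $\gamma\in P$. There $G_{\kappa_j}$ and $G_{\kappa_{j+1}}$ are translations, so (9) and the formulas of Step 3 give $s=\beta(\gamma)$ on both sides.

Since $s$ is bounded, $f_\gamma$ extends continuously to each zero $z$ of $X$, with value $z+\pi(\gamma)\tau$. By (12), $f_\gamma$ preserves $\mu$. Hence $\Phi f_\gamma\Phi^{-1}$ is holomorphic, as isolated singularities are removable.

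*Step 5. The conjugacy.* On the upper part of $\Phi(\Sigma_j)$ put
$$\Theta:=G_{\gamma_j}\circ\chi_j\circ\omega_j\circ\Phi^{-1}.$$
By the second line of (10), these maps fit together. As $\gamma_j+a_j=j\tau$, they define an element of $\mathcal G$. By Step 2 and (11),
$$|\Theta-\mathrm{id}|\le e^{-2\sqrt\nu}\quad\text{on }\{|\operatorname{Re}z|<\nu^5,\ \operatorname{Im}z>x+1/(2\sqrt\nu)\}.\tag{14}$$
This contains ii.

Equation (12) says that $\Theta^{-1}G_\gamma\Theta=\Phi f_\gamma\Phi^{-1}$ near $i\infty$. So (8), (11) and (13) give the control of $V$ and $P$. For $\gamma=t$ we have $\kappa_j=0$ and $s=0$, so $F_t$ is a translation. The control of $\Gamma$ then follows from (14) and periodicity. For iii, take the image under $\Phi$ of the zero of $X$ in $\Sigma_0$ where $\xi=e^{2\pi i/N}$. ∎

### 4.2. Choice of the resonances

Suppose that $(*)$ fails along $(k_n)$. For $k=k_n$, write $q,\varepsilon,\theta$ for $q_k,\varepsilon_k,\theta_k$, and put
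$$\delta:=q\alpha-p_k,\qquad L:=\min\{\log\log(1/\varepsilon),\ \log S(k_n,k_{n+1}),\ q\}.$$
Keep only the indices with $q$ large and $L\ge\sqrt q$. By (1) and (2), still $\sum L/q=\infty$. Let $q^+$ denote the next denominator kept. To each remaining index we attach a *block* of resonances.

The *primary* resonance of the block is $(\Gamma,\pi,q,L)$, where
$$\pi\Big(n_0+\sum n_j\alpha_j\Big):=n_0q+\sum n_jp_{k,j}.$$
Its kernel $K$ has rank three, and each $\kappa=n_0+\sum n_j\alpha_j\in K$ satisfies $q\kappa=\sum n_j\delta_j$.

Let $Q\le\varepsilon q^+$ be a best denominator of $\theta$, and let $b\in\mathbb Z^3$ be the vector nearest to $Q\delta/\varepsilon$. This vector is primitive. The homomorphism $\kappa\mapsto\sum n_jb_j$ sends $\delta_j$ to $qb_j$, so it maps $K$ onto $m'\mathbb Z$ for some divisor $m'$ of $q$. Divide it by $m'$ to obtain $\pi'$, and put
$$\nu:=\frac{qQ}{m'\varepsilon}\in\Big[\frac Q\varepsilon,\frac{qQ}\varepsilon\Big],\qquad L':=\min\Big\{\log\log\frac1{\|Q\theta\|},\ \nu^2\Big\}.$$
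If $L'\ge\sqrt\nu$, then $(K,\pi',\nu,L')$ is a resonance, which we call *secondary*. Different values of $Q$ give different kernels, all of rank two.

The denominators with $L'<\sqrt\nu$ contribute at most $C\sum_Q\sqrt{q\varepsilon/Q}\le1$ to the quantity $\varepsilon\mathcal L(\theta,\varepsilon q^+)\ge e^L$. Hence the secondary resonances of the block satisfy
$$\sum\frac{L'}{20\nu}\ge\min\Big\{\frac{e^L-1}{40q},\frac1{20\varepsilon}\Big\}\ge e^{L/3}.\tag{15}$$

By (1), each frequency $\nu$ in a block, other than the last, is followed by one that is at least $\exp(\nu^3)$. All of them are at most $qq^+$. After keeping only the even or only the odd blocks, the same separation holds between blocks. We choose the parity so that $\sum L/q=\infty$.

One more selection is needed. By (7), a non-zero element of $\Gamma$ lies in only finitely many kernels. Join each block to the last later block, if there is one, whose primary kernel contains the last secondary kernel of the given block. Each block has at most one later neighbor, so this graph is a forest. Color it with two colors, and keep a color on which $\sum L/q=\infty$.

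List the resonances of the remaining blocks by increasing frequency, as $(V_n,\pi_n,\nu_n,L_n)$ with kernels $K_n$. Define $P_1:=0$, and
$$P_{n+1}:=\begin{cases}P_n\cap K_n,&n\text{ primary},\\K_n,&n\text{ secondary}.\end{cases}$$
Then $P_n\subset V_n$ has rank at most two, and $E_n:=P_n\cap K_n$ is contained in $P_{n+1}$.

Put $t_1:=1$. Choose $t_{n+1}>0$, of size at most $\nu_n^4$ and outside $K_{n+1}$, by the first of these rules that applies:

1. If $E_n$ has rank one and $E_n\not\subset K_{n+1}$, take its generator.
2. If $P_{n+1}\not\subset K_{n+1}$, take an element of $P_{n+1}$.
3. Take one of the numbers $|\delta_j|$ of the block containing $n$.

Rule 3 can be followed, since the $\delta_j$ span a primary kernel over $\mathbb Q$, and $K_{n+1}$ does not contain that kernel. This rule is used at most twice per block. Together with (7), this gives $t_n\le1$ and $\sum t_n<\infty$.

**Lemma 4.2.** *For each $n$, either $E_n\subset\mathbb Zt_{n+1}$, or $E_n$ satisfies (b) of Proposition 4.1 with $\nu=\nu_n$.*

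*Proof.* By (7), condition (b) holds whenever $E_n$ lies in the kernel of a resonance of frequency at least $\exp(\nu_n^3)$. With rule 1, this settles the case of rank at most one.

Suppose that $E_n$ has rank two. Secondary kernels in one block are distinct, so $n$ is primary or is the first secondary resonance of its block. In both cases $E_n$ is the last secondary kernel of the preceding block, and it lies in the primary kernel of the present block. These two blocks have the same color, so they are not joined. Hence $E_n$ also lies in the primary kernel of a still later block, of either color, and (b) holds. ∎

### 4.3. The limit

Define heights by $x_1=y_1=0$ and
$$\begin{aligned}y_{n+1}&:=y_n+\frac{L_n}{20\nu_n},&x_{n+1}&:=y_{n+1}-e^{L_n/3}&&(n\text{ primary}),\\ y_{n+1}&:=y_n-\frac1{\sqrt{\nu_n}},&x_{n+1}&:=\min\Big\{x_n+\frac{L_n}{20\nu_n},\ y_{n+1}\Big\}&&(n\text{ secondary}).\end{aligned}$$
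By (15), $x_n=y_n$ whenever $n$ is primary. By our selections, $y_n\to\infty$.

Say that an action has *type $n$* if $t_n$ acts as a translation and the groups $\Gamma$, $V_n$, $P_n$ are $\nu_n$-controlled on $H_{y_n}$, $H_{x_n}$, $H_{-\nu_n}$, respectively.

Proposition 4.1 turns an action of type $n+1$ into one of type $n$. Indeed, use the heights $x=y=y_{n+1}$ when $n$ is primary, and $x=x_{n+1}$, $y=y_{n+1}$ when $n$ is secondary. They lie in $[-\nu_n,\nu_n]$. The group $K_n$ is $V_{n+1}$ in the first case and $P_{n+1}$ in the second, so it has the required control. Lemma 4.2 supplies (a) or (b).

*Proof of Theorem A.* Sufficiency is Theorem B. Suppose that $(*)$ fails.

The action by translations has every type. Start from it at an index $M$, descend to index $1$, and let $M\to\infty$ along a diagonal subsequence. By Montel's theorem we obtain actions $F^n$ of type $n$, and maps $\Theta_n$, that satisfy ii and iii of Proposition 4.1. The deviations still tend to zero, because they decay at a uniform exponential rate. On the upper part of $\{|\operatorname{Re}z|<2\}$ we have
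$$\Theta_n\circ F^n_\gamma=F^{n+1}_\gamma\circ\Theta_n\qquad(\gamma=1,\alpha_1,\alpha_2,\alpha_3,t_{n+1}).\tag{16}$$

Since $t_1=1$, the action $F^1$ comes from three commuting germs with rotation vector $\alpha$. Suppose that it is linearized by $W_1$. Choose $Y_1\ge0$ with $|W_1'-1|\le1/2$ on $H_{Y_1}$, and put $Y_{n+1}:=Y_n+t_n+3/\sqrt{\nu_n}$. We show by induction that $Y_n\ge y_n$, and that $F^n$ is linearized by a map $W_n$ with $|W_n'-1|\le1/2$ on $H_{Y_n}$.

First, $Y_n\ge y_{n+1}$. This is clear when $n$ is secondary. If it failed for a primary $n$, the identity $W_n\circ F^n_\kappa=W_n+\kappa$ would continue analytically to the fixed point of Proposition 4.1-iii. That is absurd for $\kappa\neq0$.

Next, $|W_n'-1|\le e^{-2\pi}/2$ on $H_{Y_n+t_n}$, by periodicity. So $W_{n+1}:=W_n\circ\Theta_n^{-1}$ satisfies $|W_{n+1}'-1|\le1/2$ on $\{|\operatorname{Re}z|<3,\ \operatorname{Im}z>Y_{n+1}\}$. By (16), it commutes with the translation by $t_{n+1}$. It therefore extends to $H_{Y_{n+1}}$ as an element of $\mathcal G$, and by (16) again it linearizes $F^{n+1}$.

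This completes the induction. But $(Y_n)$ is bounded, while $y_n\to\infty$. So $F^1$ is not linearizable. ∎

## 5. Linearizing vectors with a divergent series

*Proof of Theorem C.* We construct a vector $\alpha$ that satisfies $(*)$ and $\mathcal L(\alpha,\infty)=\infty$.

*Step 1. The construction.* Enumerate the rational affine hyperplanes of $\mathbb R^d$. Start with a large prime $Q_1$ and a vector $P_1\in\mathbb Z^d\cap[Q_1/4,3Q_1/4]^d$. Given $Q_n$ and $P_n$, put
$$e_n:=\exp(-e^{Q_n/n}),$$
and choose a prime $Q=Q_{n+1}\in[e_n^{-3},2e_n^{-3}]$. The vectors $P\in\mathbb Z^d$ with $|P/Q-P_n/Q_n|\le e_n/(2Q_n)$ fill a box of side $s\ge\sqrt Q$. We choose $P_{n+1}=P$ in this box so that:

- for every $k\le n$, the vector $Q_kP-QP_k$ is non-zero and the gcd of its entries is at most $Q_k^3$;
- the point $P/Q$ is at distance at least $1/Q$ from the $n$-th hyperplane.

This is possible. A given integer $m$ divides all entries of $Q_kP-QP_k$ for at most $(sQ_k/m+1)^d$ points of the box. Summing over $Q_k^3<m\le QQ_k$ and $k\le n$, the first requirement excludes at most $C\sum_k(s^dQ_k^{3-2d}+QQ_k)$ points. The second excludes at most $Cs^{d-1}$. As $d\ge3$, the total is less than $s^d/2$.

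The limit $\alpha:=\lim P_n/Q_n$ avoids all the hyperplanes and satisfies $|Q_n\alpha-P_n|\le e_n$.

*Step 2. The best denominators of $\alpha$.* For $0<q<Q_n$ we have $\|q\alpha\|\ge1/Q_n-e_n\ge1/(2Q_n)$. So $Q_n$ is a best denominator. By (1), its successor lies in $[1/(2e_n),Q_{n+1}]$. The corresponding term of $\mathcal L(\alpha,\infty)$ is $1/n+O(1/Q_n)$, so this series diverges.

Every other best denominator $q_k>Q_1$ satisfies $q_{k+1}\le16q_k^3$. These contribute a finite amount to $(*)$. Since $S(k,l)$ is non-decreasing in $l$, it suffices to check $(*)$ along subsequences of $(Q_n)$.

*Step 3. If $q_k=Q_n$ and $q_l=Q_{n'}$, then $S(k,l)\le CQ_n^3n'$.* Put $\varepsilon=\varepsilon_k$, so that $\varepsilon\ge1/(2Q_{n+1})$. For $j>n$, the vector $Q_nP_j-Q_jP_n$ is within $Q_ne_j$ of $Q_j(Q_n\alpha-P_n)$. Divide it by the gcd of its entries. Let $R_j$ be the modulus of the resulting entry in the position omitted from $\theta_k$. Then
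$$\frac{\varepsilon Q_j}{2Q_n^3}\le R_j\le Q_j,\qquad\|R\theta_k\|\ge\frac1{R_j}-CQ_ne_j\ge\frac1{2Q_j}\quad(0<R<R_j).$$
By (1), a best denominator $R<R_j$ of $\theta_k$ has a successor $R^+$ with $\operatorname{Log}\operatorname{Log}R^+\le CQ_{j-1}$.

Group the best denominators $R\le\varepsilon Q_{n'}$ according to the least $j>n$ with $R<R_j$. Only $j\le n'+1$ can occur. By (2), the group $j=n+1$ contributes at most $C\varepsilon Q_n\le C$ to $S(k,l)$. Every other group contributes at most $C\varepsilon Q_{j-1}/R_{j-1}\le CQ_n^3$.

*Step 4.* Let $Q_n<Q_{n'}$ be consecutive members of a subsequence. The corresponding term of $(*)$ is at most
$$C\min\Big\{\frac1n,\ \frac{\log Q_n+\log n'}{Q_n}\Big\}.$$
The terms with $n'\le2n$ have a finite sum, by the second bound. The terms with $n'>2n$ have a finite sum, by the first. So $(*)$ holds, and $\alpha$ is linearizing by Theorem B. ∎

## 6. Estimates on the Fatou coordinate

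The use of Green's formula below follows [Che, §5.3].

*Proof of Proposition 1.1.* For $|\lambda|<1$, let $\Phi_\lambda$ be the solution for $\lambda\mu/(2\eta)$ that fixes $0$ and $1$. It is $3$-quasiconformal, and $\Phi_\lambda(z)$ is holomorphic in $\lambda$, by the Ahlfors–Bers theorem [AB]. It conjugates $z\mapsto z+1$ to an affine map that has no fixed point and sends $0$ to $1$. Hence $\Phi_\lambda(z+1)=\Phi_\lambda(z)+1$.

The maps $\Phi_\lambda(\cdot+z_0)-\Phi_\lambda(z_0)$ fix $0$ and $1$, so they lie in a compact family. Thus the oscillation of $\Phi_\lambda-\mathrm{id}$ on disks of radius $2$ is at most $C$. The image of a unit square has bounded area, so $\iint|\partial\Phi_\lambda|\le C$ over every unit square.

Let $M(s)$ be the mean of $\Phi_\lambda-\mathrm{id}$ on the segment $[is,is+1]$. Apply Green's formula on $[0,1]\times[s_1,s_2]$, where the vertical sides cancel. Under the assumption of ii, for $y\le s_1<s_2$, this gives
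$$|M(s_2)-M(s_1)|\le2\iint|\bar\partial\Phi_\lambda|\le C\sum_{n\ge0}e^{-b(s_1+n-y)}\le C(1+1/b)e^{-b(s_1-y)}.$$
So the oscillation on $H_y$ is at most $C(1+1/b)$, and $M$ has a limit. As $\operatorname{Im}z_0\to\infty$, the normalized maps above tend to the identity. Hence $\Phi_\lambda-\mathrm{id}$ has the same limit.

Finally, $\Phi_\lambda(z)-\Phi_\lambda(z')-(z-z')$ vanishes at $\lambda=0$. The Schwarz lemma at $\lambda=2\eta$ multiplies both oscillation bounds by $2\eta$. ∎

*Proof of Proposition 1.2.* If $\ell$ has a lower end, prolong it vertically by $60$. As the model we take the linear interpolation used by Shishikura [Shi]:
$$\Lambda(p+s):=p+s+s\,(A(p)-p-1),\qquad p\in\ell,\quad0\le s\le1.$$
By Cauchy's estimate, $\Lambda-\mathrm{id}$ and its first derivatives are bounded by $C\eta\min\{1,e^{-b(\operatorname{Im}p-y_1)}\}$. So $\Lambda$ is a quasiconformal map onto the region between $\ell$ and $A(\ell)$, and $\Lambda(p+1)=A(\Lambda(p))$.

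Extend its Beltrami coefficient periodically, and by zero below the end of $\ell$. Let $\Xi$ be the solution given by Proposition 1.1. Then $\Phi:=\Xi\circ\Lambda^{-1}$ is conformal, and $\Phi\circ A=\Phi+1$ on $\ell$.

This relation and Morera's theorem extend $\Phi$ to the $52$-neighborhood of the original path, in a bounded number of steps. Each step changes $\Phi-\mathrm{id}$ by at most $\eta$, and by an amount that tends to zero at $i\infty$. By Proposition 1.1-i, the oscillation of $\Phi-\mathrm{id}$ on unit disks is at most $C\eta$, so $|\Phi'-1|\le C\eta$. The remaining assertions follow from Proposition 1.1-ii, after subtracting the limit of $\Phi-\mathrm{id}$. ∎

## References

[AB] L. Ahlfors and L. Bers, *Riemann's mapping theorem for variable metrics*, Ann. of Math. 72 (1960).

[ACE] A. Avila, D. Cheraghi and A. Eliad, *Analytic maps of parabolic and elliptic type with trivial centralisers*, Ann. Inst. H. Poincaré Anal. Non Linéaire 39 (2022), 885–903.

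[Bis] K. Biswas, *Simultaneous linearization of commuting germs of holomorphic diffeomorphisms*, arXiv:0911.2766.

[Brj] A. D. Brjuno, *Analytic form of differential equations*, Trans. Moscow Math. Soc. 25 (1971).

[Che] D. Cheraghi, *Typical orbits of quadratic polynomials with a neutral fixed point: Brjuno type*, arXiv:1202.2282.

[FK] B. Fayad and K. Khanin, *Smooth linearization of commuting circle diffeomorphisms*, Ann. of Math. 170 (2009).

[MY] S. Marmi and J.-C. Yoccoz, *Some open problems related to small divisors*, in Lecture Notes in Math. 1784, Springer, 2002.

[Mos] J. Moser, *On commuting circle mappings and simultaneous Diophantine approximations*, Math. Z. 205 (1990).

[PM1] R. Pérez-Marco, *Sur les dynamiques holomorphes non linéarisables et une conjecture de V. I. Arnold*, Ann. Sci. École Norm. Sup. 26 (1993), 565–644.

[PM2] R. Pérez-Marco, *Nonlinearizable holomorphic dynamics having an uncountable number of symmetries*, Invent. Math. 119 (1995).

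[Rai] J. Raissy, *Holomorphic linearization of commuting germs of holomorphic maps*, arXiv:1005.3434.

[Ran] T. Ransford, *Potential theory in the complex plane*, Cambridge University Press, 1995.

[Shi] M. Shishikura, *Bifurcation of parabolic fixed points*, in The Mandelbrot set, theme and variations, Cambridge University Press, 2000.

[Yoc] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).
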